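\documentclass[a4paper,12pt]{scrartcl}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thrm}{Theorem}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{lem}[thrm]{Lemma}
\newtheorem{cor}[thrm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thrm]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Ind}{\mathbf{1}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\blfootnote}[1]{\begingroup\renewcommand\thefootnote{}%
  \footnote{#1}\addtocounter{footnote}{-1}\endgroup}

\title{A Wiener--Hopf inequality for L\'evy processes in arbitrary sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
The Wiener--Hopf factorisation and the arcsine law describe how a L\'evy
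process leaves and occupies a half-line. We show that both survive, as
inequalities, for every L\'evy process in $\RR^d$ and every Borel set. We then
give three applications to a strictly $\alpha$-stable process $X$. If $\Gamma$
is a cone and $\rho=\PP(X_1\in\Gamma)$, the occupation time of $\Gamma$ is
dominated in convex order by the generalised arcsine law, and the exit exponent
of $\Gamma$ is at least $\alpha(1-\rho)$. Both bounds are attained by
half-spaces. As a result, the Friedland--Hayman inequality holds for all
strictly stable processes, and the exponent in the fractional
Alt--Caffarelli--Friedman formula equals $\alpha/2$.%
\blfootnote{\textit{Keywords and phrases:} L\'evy processes, Wiener--Hopf
factorisation, arcsine law, convex order, stable processes, cones,
Friedland--Hayman inequality.}%
\blfootnote{\textit{MSC 2020 classification:} 60G51, 60G52, 60G50, 60E15, 35R11.}
\end{abstract}

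\section{Introduction}

Most of what can be said exactly about the fluctuations of a L\'evy process
comes from the Wiener--Hopf factorisation. For stable processes on the line, it
has been particularly effective in combination with the Lamperti transform. The
hypergeometric processes of Kuznetsov and Pardo \cite{KP}, and the extended
class of Kyprianou, Pardo and Watson \cite{KPW}, have explicit factors, and
these yield the laws of the exit time from a half-line, the hitting time of
zero and the time spent positive before then. The sets in these problems are
the cones of $\RR$, and one would like to answer the same questions for the
cones of $\RR^d$. A Lamperti representation is still available there
\cite{KRS}, but the classical factorisation is not. It relies on a half-line and
its complement both being closed under addition, and half-spaces are
essentially the only cones with this property.

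In this work, we show that the formulas for the half-line remain true for
every L\'evy process and every Borel set, provided that they are read as
inequalities. No assumption of symmetry, regularity or convexity is needed. For
stable processes in cones, the resulting bounds are sharp, and one of them
settles a question from the theory of nonlocal free boundary problems.

\medskip\noindent
Let us begin with the classical results. Let $X$ be a L\'evy process in $\RR^d$,
started from zero under $\PP$. The \emph{occupation time} and \emph{exit time}
of a Borel set $A$ are
\[
  O_t(A)=\int_0^t \Ind_A(X_s)\,\dd s,\qquad \tau_A=\inf\{s>0: X_s\notin A\}.
\]
Take $U_1,U_2,\dotsc$ independent, uniform on $(0,1)$ and independent of $X$.
Break the interval $[0,t]$ at the points $t_0=t$, $t_i=U_it_{i-1}$, and put
\begin{equation}\label{e:sticks}
  \ell_i=t_{i-1}-t_i,\qquad \xi_i=X_{t_{i-1}}-X_{t_i},\qquad
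  O^*_t(A)=\sum_{i\ge1}\ell_i\Ind_A(\xi_i).
\end{equation}
The law of $O_t^*(A)$ depends only on the numbers $\PP(X_u\in A)$, $u\le t$.
If $t$ is replaced by an independent exponential time $\ee_q$ of rate $q>0$,
then the $\ell_i$ form a Poisson point process of intensity
$e^{-qu}u^{-1}\dd u$. By marking, the $\xi_i$ form one of intensity
\[
  \nu_q(\dd x)=\int_0^\infty e^{-qu}\,\PP(X_u\in\dd x)\,\frac{\dd u}{u}.
\]
Since $\EE[1\wedge|X_u|]=O(\sqrt u)$ as $u\to0$, the sum
$Y_A=\sum_i\xi_i\Ind_A(\xi_i)$ then converges absolutely. It is infinitely
divisible, and $X_{\ee_q}=Y_A+Y_{A^c}$ with independent summands.

When $d=1$ and $A=[0,\infty)$, this decomposition is the \emph{Wiener--Hopf
factorisation}: $Y_A$ and $Y_{A^c}$ have the laws of the supremum and the infimum
of $X$ up to time $\ee_q$. In this case
\begin{align}
  O_t(A)&\overset{d}{=}O^*_t(A),\label{e:SA}\\
  \PP(\tau_A>\ee_q,\ X_{\ee_q}\in\dd x)&=e^{-\nu_q(A^c)}\,\PP(Y_A\in\dd x).\label{e:WH}
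\end{align}
These identities go back to Sparre Andersen \cite{SA} and Spitzer \cite{Spi};
see also \cite[Chapter VI]{Ber} and \cite{GS}. The formulation by stick-breaking
is due to Pitman and Uribe Bravo \cite{PU}. Factorisations for random walks in
convex cones were found by Greenwood and Shaked \cite{GrS} and by Mogul'skii and
Pecherskii \cite{MP}, but their factors are no longer given by the
one-dimensional marginals of the walk.

We prove that, for arbitrary $A$, the left-hand side of \eqref{e:SA} is
\emph{smaller in convex order} than the right-hand side, and that \eqref{e:WH}
holds with $\le$ in place of equality. In particular,
\[
  \PP(\tau_A>t)\le 5\exp\Bigl(-\int_0^t\PP(X_u\notin A)\,\frac{\dd u}{u}\Bigr).
\]
We are not aware of any earlier inequality of this kind.

Suppose now that $X$ is strictly $\alpha$-stable and that $\Gamma$ is a cone, and
write $\rho=\PP(X_1\in\Gamma)$. For a half-space, $O_1(\Gamma)$ has the
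generalised arcsine law with parameter $\rho$. Bingham and Doney \cite{BD} found
that this fails for planar Brownian motion in a quadrant, and Meyre and Werner
\cite{MW} estimated the tails of the true law. We show that the arcsine law is
always an upper bound in convex order.

The exit time $\tau_\Gamma$ has finite moments up to a critical order
$\beta(\Gamma)/\alpha$. For isotropic processes with $\alpha<2$, the exponent
$\beta(\Gamma)$ has been studied by DeBlassie \cite{DeB}, Kulczycki \cite{Kul},
and Ba\~nuelos and Bogdan \cite{BB}. Its asymptotics are known for narrow cones
\cite{BSS} and as $\alpha\to2$ \cite{TTV}, but there is no general formula. For
Brownian motion, Friedland and Hayman \cite{FH} proved, by symmetrisation and
estimates for an ordinary differential equation, that
$\beta(\Gamma)\ge2(1-\rho)$, with a better bound when $\rho<1/4$. The
consequence that $\beta(\Gamma_1)+\beta(\Gamma_2)\ge 2$ for disjoint cones is the
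basis of the monotonicity formula of Alt, Caffarelli and Friedman \cite{ACF}.
Its analogue for the fractional Laplacian was left open by Terracini, Verzini
and Zilio \cite{TVZ14,TVZ16}; see also \cite{TTV}. We prove that
\[
  \beta(\Gamma)\ge\alpha(1-\rho)
\]
for every strictly stable process, isotropic or not, and that in the isotropic
case with $\alpha<2$ and $0<\rho<1$, equality forces $\Gamma$ to be a half-space.

\medskip\noindent
The paper is arranged as follows. Section~\ref{s:occ} contains a combinatorial
identity, from which we deduce the comparison of occupation times.
Section~\ref{s:exit} contains the Wiener--Hopf inequality. In
section~\ref{s:app} we turn to stable processes, and treat in turn the arcsine
law, the exit exponent and the Friedland--Hayman inequality.

\section{The occupation time}\label{s:occ}

We begin in a finite setting. Let $E$ be a set with $n\ge1$ elements, and let
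$f$ be any function from the non-empty subsets of $E$ to $\{0,1\}$. For disjoint
non-empty $F,G\subset E$, define the \emph{defect}
\[
  \delta(F,G)=\Ind\{f(F)=f(G)\ne f(F\cup G)\}.
\]
List the elements of $E$ in uniformly random order, let $E_k$ be the set of the
first $k$, and put
\[
  N_k=\sum_{j=1}^k f(E_j),\qquad 0\le k\le n.
\]
For a function $\Phi$ on $\{0,\dotsc,n\}$ and $l\ge1$, write
\[
  \Delta_l\Phi(z)=\Phi(z+l+1)-\Phi(z+l)-\Phi(z+1)+\Phi(z).
\]
This is non-negative when $\Phi$ is convex.

Everything in the paper rests on the next identity. As in the classical proof
of Sparre Andersen's theorem \cite[XII.8]{Fel}, we argue by removing the last
element; the new point is that the error can be computed, and has a sign.

\begin{lem}\label{l:key}
For every function $\Phi$ on $\{0,\dotsc,n\}$,
\begin{multline}\label{e:key}
  \sum_{k=0}^{n-1}\EE\,\Phi\bigl(N_k+(n-k)f(E\setminus E_k)\bigr)-n\,\EE\,\Phi(N_n)\\
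  =\sum_{1\le k<m\le n}\EE\bigl[\delta(E_k,E_m\setminus E_k)\,
   \Delta_{m-k}\Phi(N_{k-1}+N_n-N_m)\bigr].
\end{multline}
\end{lem}

\begin{proof}
Denote the left-hand side by $D(E,\Phi)$. We use induction on $n$. Both sides
vanish when $n=1$, so let $n\ge2$, and put
\[
  \eps=f(E),\qquad a_k=f(E_k),\qquad b_k=f(E\setminus E_k).
\]
Given the set $E_{n-1}$, its elements are listed in uniform order, and
$N_n=N_{n-1}+\eps$. By the induction hypothesis, the terms with $m\le n-1$ on the
right of \eqref{e:key} therefore add up to
$D'=\EE\,D(E_{n-1},\Phi(\cdot+\eps))$. We must show that $D(E,\Phi)-D'$ is the sum
of the terms with $m=n$.

By definition,
\[
  D'=\sum_{k=1}^{n-1}\EE\,\Phi\bigl(N_{k-1}+\eps+(n-k)f(E_{n-1}\setminus E_{k-1})\bigr)
   -(n-1)\,\EE\,\Phi(N_n).
\]
Exchanging the $k$th and $n$th entries of the list preserves its law, does not
alter $N_{k-1}$, and turns $E_{n-1}\setminus E_{k-1}$ into $E\setminus E_k$.
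Hence, with the notation $\Phi_k(a,b)=\Phi(N_{k-1}+a+(n-k)b)$,
\[
  D(E,\Phi)-D'=\EE\Bigl[\Phi(n\eps)-\Phi(N_n)
   +\sum_{k=1}^{n-1}\bigl(\Phi_k(a_k,b_k)-\Phi_k(\eps,b_k)\bigr)\Bigr].
\]
The sequence $N_k+(n-k)\eps$ equals $n\eps$ at $k=0$ and $N_n$ at $k=n-1$, and so
\[
  \Phi(N_n)-\Phi(n\eps)=\sum_{k=1}^{n-1}\bigl(\Phi_k(a_k,\eps)-\Phi_k(\eps,\eps)\bigr).
\]
Substituting, we obtain
\[
  D(E,\Phi)-D'=\sum_{k=1}^{n-1}\EE\bigl[\Phi_k(a_k,b_k)-\Phi_k(\eps,b_k)
   -\Phi_k(a_k,\eps)+\Phi_k(\eps,\eps)\bigr].
\]
The expression in brackets vanishes if $a_k=\eps$ or $b_k=\eps$. Otherwise
$a_k=b_k=1-\eps$, which is to say $\delta(E_k,E\setminus E_k)=1$. In that case,
for either value of $\eps$, it equals
\[
  \Phi_k(1,1)-\Phi_k(0,1)-\Phi_k(1,0)+\Phi_k(0,0)=\Delta_{n-k}\Phi(N_{k-1}).
\]
These are the terms with $m=n$, as required.
\end{proof}

We apply this first to a random walk $S$ in $\RR^d$ with $S_0=0$. Let
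$n=n_0>n_1>\dotsb>n_J=0$ be a random sequence, independent of $S$, in which
$n_i$ is uniform on $\{0,\dotsc,n_{i-1}-1\}$ given the earlier terms. The
differences $n_{i-1}-n_i$ are distributed as the cycle lengths of a uniform
permutation.

\begin{prop}\label{p:walk}
Let $A$ be a Borel set, and put
\[
  N=\sum_{k=1}^n\Ind_A(S_k),\qquad
  N^*=\sum_{i=1}^J(n_{i-1}-n_i)\Ind_A(S_{n_{i-1}}-S_{n_i}).
\]
Then $\EE[w(S_n)\Phi(N)]\le\EE[w(S_n)\Phi(N^*)]$ for every convex $\Phi$ and every
bounded Borel $w\ge0$.
\end{prop}

\begin{proof}
In the setting of Lemma~\ref{l:key}, take $(n_i)$ independent of the list. We
claim that, for convex $\Phi$,
\begin{equation}\label{e:comb}
  \EE\,\Phi(N_n)\le
  \EE\,\Phi\Bigl(\sum_{i=1}^J(n_{i-1}-n_i)f(E_{n_{i-1}}\setminus E_{n_i})\Bigr).
\end{equation}
The right-hand side of \eqref{e:key} is non-negative, so on dividing by $n$ we
find
\[
  \EE\,\Phi(N_n)\le\EE\,\Phi\bigl(N_{n_1}+(n-n_1)f(E\setminus E_{n_1})\bigr).
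\]
Given $n_1$ and the set $E_{n_1}$, the elements of $E_{n_1}$ are in uniform order
and the term $(n-n_1)f(E\setminus E_{n_1})$ is a constant. A translate of $\Phi$ is
convex, so \eqref{e:comb} follows by induction on $n$.

Now condition on the steps $x_1,\dotsc,x_n$ of $S$, and apply \eqref{e:comb} with
$E=\{1,\dotsc,n\}$ and $f(F)=\Ind_A(\sum_{j\in F}x_j)$. Multiply by $w(S_n)$ and
take expectations. Permuting the steps at random changes neither $S_n$ nor the
law of the walk, and this gives the result.
\end{proof}

We come to the main result of this section. For $y,z\in\RR^d$, write
\[
  \delta_A(y,z)=\Ind\{\Ind_A(y)=\Ind_A(z)\ne\Ind_A(y+z)\}.
\]
This function vanishes identically if and only if $A$ and $A^c$ are both closed
under addition.

\begin{thrm}\label{t:occ}
Let $X$ be a L\'evy process in $\RR^d$, let $A$ be a Borel set and let $t>0$. For
every continuous convex $\Phi$ on $[0,t]$ and every bounded Borel $w\ge0$,
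\begin{equation}\label{e:occ}
  \EE\bigl[w(X_t)\Phi(O_t(A))\bigr]\le\EE\bigl[w(X_t)\Phi(O^*_t(A))\bigr].
\end{equation}
Furthermore, if $X'$ is an independent copy of $X$, then
\begin{equation}\label{e:var}
  \EE[O_t^*(A)^2]-\EE[O_t(A)^2]
  =\iint_{u,v>0,\ u+v<t}\EE[\delta_A(X_u,X'_v)]\,\dd u\,\dd v,
\end{equation}
and $O_t(A)$ has the law of $O^*_t(A)$ if and only if this integral is zero.
\end{thrm}

\begin{proof}
We use two standard formulas for the lengths $\ell_i$, which follow from the fact
that they are in size-biased order. For Borel $g,h\ge0$,
\begin{equation}\label{e:corr}
  \EE\sum_i\ell_ig(\ell_i)=\int_0^tg(u)\,\dd u,\qquad
  \EE\sum_{i\ne j}\ell_i\ell_jh(\ell_i,\ell_j)=\iint_{u+v<t}h(u,v)\,\dd u\,\dd v.
\end{equation}
Given the lengths, the $\xi_i$ are independent, and $\xi_i$ has the law of $X$ at
time $\ell_i$.

Define a finite measure by $\mu(B)=\int_0^t\PP(X_s\in B)\,\dd s$. By
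\eqref{e:corr}, both $O_t(B)$ and $O_t^*(B)$ have mean $\mu(B)$. Replacing $A$ by
$B$ therefore changes either of them by at most $\mu(A\triangle B)$ in $L^1$. The
Borel sets with $\mu$-null boundary form an algebra which generates the Borel
$\sigma$-field, so they approximate every Borel set in $\mu$-measure. It is thus
enough to prove \eqref{e:occ} when $\mu(\partial A)=0$. In this case, almost
surely, $X_s\notin\partial A$ for almost every $s\le t$, and
$\xi_i\notin\partial A$ for every $i$.

Apply Proposition~\ref{p:walk} to the walk $S_k=X_{kt/n}$ and the function
$z\mapsto\Phi(tz/n)$, taking $n_i=\lfloor U_in_{i-1}\rfloor$, and let
$n\to\infty$. By right-continuity and dominated convergence, $tN/n\to O_t(A)$
almost surely. Next, $tn_i/n\to t_i$ for each $i$, and $X$ is almost surely
continuous at each $t_i$. Hence the $i$th term of $tN^*/n$ converges to
$\ell_i\Ind_A(\xi_i)$. The terms after the $j$th add up to at most $tn_j/n$, whose
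limit $t_j$ tends to zero with $j$. So $tN^*/n\to O_t^*(A)$ almost surely, and
\eqref{e:occ} follows by bounded convergence.

For \eqref{e:var}, abbreviate $a=\Ind_A(X_u)$, $b=\Ind_A(X'_v)$ and
$c=\Ind_A(X_u+X'_v)$. The Markov property and the symmetry between $u$ and $v$
give the first of the following formulas, and \eqref{e:corr} gives the second:
\[
  \EE[O_t(A)^2]=\iint_{u+v<t}\EE[(a+b)c]\,\dd u\,\dd v,\qquad
  \EE[O^*_t(A)^2]=\iint_{u+v<t}\EE[c+ab]\,\dd u\,\dd v.
\]
It remains to observe that $c+ab-(a+b)c=(c-a)(c-b)=\delta_A(X_u,X_v')$.

Finally, the function $x\mapsto\EE[(O^*_t(A)-x)^+]-\EE[(O_t(A)-x)^+]$ is
continuous, and is non-negative by \eqref{e:occ}. Its integral over $x>0$ is half
of \eqref{e:var}, and it vanishes identically if and only if the two laws agree.
\end{proof}

\begin{rem}
If $A$ is a half-space with the origin on its boundary, then $\delta_A=0$ and we
recover \eqref{e:SA}. Applying \eqref{e:occ} to both $w$ and $\sup w-w$ shows that
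it is then an equality for every $w$.
\end{rem}

\section{The exit time}\label{s:exit}

We now let $\Phi$ concentrate at zero, and obtain the inequality of the title.
Recall $\nu_q$ and $Y_A$ from the introduction.

\begin{thrm}[Wiener--Hopf inequality]\label{t:WH}
Let $X$ be a L\'evy process in $\RR^d$, let $A$ be a Borel set and let $q>0$.
Then, as measures on $\RR^d$,
\begin{equation}\label{e:WHineq}
  \PP(\tau_A>\ee_q,\ X_{\ee_q}\in\dd x)\le e^{-\nu_q(A^c)}\,\PP(Y_A\in\dd x).
\end{equation}
In particular, for every $t>0$,
\begin{equation}\label{e:tail}
  \PP(\tau_A>t)\le 5\exp\Bigl(-\int_0^t\PP(X_u\notin A)\,\frac{\dd u}{u}\Bigr).
\end{equation}
\end{thrm}

\begin{proof}
Apply Theorem~\ref{t:occ} to the set $A^c$ with $\Phi(z)=(1-z/\eps)^+$, and let
$\eps\downarrow0$. Since $\tau_A>t$ implies $O_t(A^c)=0$, and every $\ell_i$ is
positive, we obtain
\[
  \EE[w(X_t);\ \tau_A>t]\le\EE[w(X_t);\ \xi_i\in A\text{ for all }i].
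\]
Integrate against $qe^{-qt}\dd t$, so that the $\xi_i$ become a Poisson point
process of intensity $\nu_q$. The event that it has no point in $A^c$ has
probability $e^{-\nu_q(A^c)}$ and is independent of $Y_A$, and on this event
$X_{\ee_q}=Y_A$. This proves \eqref{e:WHineq}.

Now take $q=1/t$. We have $\PP(\tau_A>\ee_q)\ge(1-e^{-1})\PP(\tau_A>t)$, while the
bound $e^{-u/t}\ge1-u/t$ gives
\begin{equation}\label{e:cut}
  \nu_{1/t}(A^c)\ge\int_0^t\PP(X_u\notin A)\,\frac{\dd u}{u}-1.
\end{equation}
As $e/(1-e^{-1})<5$, the estimate \eqref{e:tail} follows.
\end{proof}

\begin{rem}
By \eqref{e:tail}, the origin is regular for a Borel set $B$ whenever
$\int_0^1\PP(X_u\in B)\,u^{-1}\dd u=\infty$. Thus the sufficiency part of
Rogozin's criterion for half-lines \cite[Proposition VI.11]{Ber} holds for all sets
and in all dimensions.
\end{rem}

For random walks we can also give the error exactly. We shall need it when we
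discuss cases of equality.

\begin{prop}\label{p:defect}
Let $S$ be a random walk in $\RR^d$ with $S_0=0$, and let $A$ be a Borel set. Put
$\tau=\inf\{n\ge1:S_n\notin A\}$ and $u_n=\PP(\tau>n)$. Then, for $n\ge1$,
\begin{equation}\label{e:rec}
  nu_n=\sum_{k=0}^{n-1}u_k\,\PP(S_{n-k}\in A)-D_n,
\end{equation}
where
\begin{equation}\label{e:Dn}
  D_n=\sum_{1\le k<m\le n}\PP\bigl(\tau\ge k,\ \delta_A(S_k,S_m-S_k)=1,\
   S_{m+1},\dotsc,S_n\in A\bigr).
\end{equation}
Consequently, coefficient by coefficient,
\[
  \sum_{n\ge0}u_ns^n\le\exp\Bigl(\sum_{n\ge1}\frac{s^n}{n}\,\PP(S_n\in A)\Bigr).
\]
\end{prop}

\begin{proof}
Condition on the steps $x_1,\dotsc,x_n$, and apply Lemma~\ref{l:key} with
$f(F)=\Ind_{A^c}(\sum_{j\in F}x_j)$ and $\Phi=\Ind_{\{0\}}$. For this function
$\Delta_l\Phi=\Phi$, and also $\delta_{A^c}=\delta_A$. Taking expectations gives
\eqref{e:rec}. The coefficients of the exponential satisfy \eqref{e:rec} with
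$D_n$ omitted, so the last claim follows by induction.
\end{proof}

\section{Three applications}\label{s:app}

From now on, $X$ is a \emph{strictly stable} process in $\RR^d$ of index
$\alpha\in(0,2]$, not confined to a hyperplane. Thus $(X_{ct})_{t\ge0}$ has the
law of $(c^{1/\alpha}X_t)_{t\ge0}$ for each $c>0$. We write $\PP_x$ for the law of
the process started at $x$, and $p$ for the density of $X_1$ under $\PP=\PP_0$.

The gradient of $p$ is integrable. Indeed, if the jumps larger than one are
removed, the characteristic function, and hence the density, is a Schwartz
function, and $p$ is the convolution of this density with a probability measure.
With $L=\int|\nabla p|$, scaling gives
\begin{equation}\label{e:TV}
  |\PP_x(X_u\in B)-\PP(X_u\in B)|\le L|x|u^{-1/\alpha}
\end{equation}
for every Borel set $B$.

A \emph{cone} is a Borel set $\Gamma$ such that $c\Gamma=\Gamma$ for all $c>0$. The
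number
\[
  \rho=\rho(\Gamma)=\PP(X_t\in\Gamma)
\]
does not depend on $t>0$, and plays the role of the positivity parameter. If $X$
is isotropic, it is the proportion of the unit sphere which lies in $\Gamma$. By
a \emph{half-space} we mean one with the origin on its boundary.

\begin{lem}\label{l:half}
Suppose that a cone $\Gamma$ and its complement both have positive Lebesgue
measure, and that $\delta_\Gamma=0$ almost everywhere on $\RR^{2d}$. Then $\Gamma$
is a half-space, up to a null set.
\end{lem}

\begin{proof}
Let $G=\{x:\Leb(\Gamma\cap(x-\Gamma))>0\}$. This is a cone, and it is open,
because the convolution of the indicators of two bounded sets is continuous. By
the hypothesis and Fubini's theorem, $G\setminus\Gamma$ is null. If $y$ is a point
of density of $\Gamma$, then $2y\in G$, and so $y\in G$. Hence $G=\Gamma$ up to a
null set. We may therefore replace $\Gamma$ by the open set $G$ in the definition
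of $G$, which shows that $G=G+G$. So $G$ is convex.

In the same way, $\Gamma^c$ agrees almost everywhere with an open convex cone
$G'$. The sets $G$ and $G'$ are non-empty and disjoint, so they are separated by a
hyperplane through the origin. Their union has full measure, and the result
follows.
\end{proof}

\subsection{The arcsine law for a cone}

The \emph{generalised arcsine law} with parameter $\rho\in(0,1)$ has density
\[
  \frac{\sin\pi\rho}{\pi}\,x^{\rho-1}(1-x)^{-\rho},\qquad 0<x<1.
\]
Let $B_\rho$ be a random variable with this law.

\begin{thrm}\label{t:arcsine}
Let $\Gamma$ be a cone with $0<\rho<1$. For every continuous convex $\Phi$ on
$[0,1]$,
\[
  \EE\,\Phi(O_1(\Gamma))\le\EE\,\Phi(B_\rho).
\]
If $p>0$ almost everywhere, then $O_1(\Gamma)$ has the law of $B_\rho$ if and only
if $\Gamma$ is a half-space, up to a null set.
\end{thrm}

\begin{proof}
The variables $\Ind_\Gamma(\xi_i)$ are independent Bernoulli variables of mean
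$\rho$, independent of the lengths $\ell_i$. So the law of $O_t^*(\Gamma)/t$ does
not depend on $t$. At time $\ee_1$, the sums $O^*(\Gamma)$ and $O^*(\Gamma^c)$
come from independent Poisson processes of intensities $\rho e^{-u}u^{-1}\dd u$
and $(1-\rho)e^{-u}u^{-1}\dd u$. They are therefore independent gamma variables,
with shape parameters $\rho$ and $1-\rho$, and it follows that $O_1^*(\Gamma)$ has
the law of $B_\rho$. The inequality is now \eqref{e:occ}.

If $p>0$ almost everywhere, the integral in \eqref{e:var} vanishes if and only if
$\delta_\Gamma=0$ almost everywhere, and we conclude by Lemma~\ref{l:half}.
\end{proof}

\begin{rem}
Let $X$ be planar Brownian motion and $\Gamma$ a quadrant, so that $\rho=1/4$ and
$\EE[B_\rho^2]=5/32$. Here $\delta_\Gamma(y,z)=1$ when $y+z\in\Gamma$ and the
vectors $y,z$ are negative in different coordinates. For $(X_u,X_v')$ this has
probability $\phi(\pi/2-\phi)/(2\pi^2)$, where $\tan^2\phi=v/u$. Integrating in
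\eqref{e:var} gives $\EE[O_1(\Gamma)^2]=5/32-1/(8\pi^2)$, in agreement with
\cite{BD}.
\end{rem}

\subsection{The exit exponent of a cone}

For a non-empty open cone $\Gamma$, define the \emph{exit exponent}
\[
  \beta(\Gamma)=\alpha\sup\{r\ge0:\EE_x[\tau_\Gamma^r]<\infty
   \text{ for all }x\in\Gamma\setminus\{0\}\}.
\]
When $X$ is isotropic and $\alpha<2$, this is the degree of homogeneity of the
Martin kernel of $\Gamma$ at infinity, which is the positive harmonic function of
the process killed outside $\Gamma$; see \cite{BB}.

\begin{thrm}\label{t:cone}
There is a constant $C$, depending only on the law of $X$, such that for every
cone $\Gamma$, every $x\ne0$ and every $t>0$,
\[
  \PP_x(\tau_\Gamma>t)\le C\Bigl(\frac{|x|^\alpha}{t}\Bigr)^{1-\rho}.
\]
In particular, every non-empty open cone satisfies
\begin{equation}\label{e:beta}
  \beta(\Gamma)\ge\alpha(1-\rho).
\end{equation}
\end{thrm}

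\begin{proof}
We take $C=5e^{\alpha L}$, so we may assume that $t\ge|x|^\alpha$. By
\eqref{e:TV},
\[
  \int_0^t\PP_x(X_u\notin\Gamma)\,\frac{\dd u}{u}
  \ge\int_{|x|^\alpha}^t\bigl(1-\rho-L|x|u^{-1/\alpha}\bigr)\frac{\dd u}{u}
  \ge(1-\rho)\log\frac{t}{|x|^\alpha}-\alpha L.
\]
Now apply \eqref{e:tail} with $A=\Gamma-x$.
\end{proof}

\begin{rem}\label{r:sharp}
If $\Gamma$ is an open half-space and $0<\rho<1$, then $\PP_x(\tau_\Gamma>t)$ is of
exact order $t^{\rho-1}$; see \cite[Proposition VIII.2]{Ber}. Thus \eqref{e:beta}
is sharp for every $\alpha$, and every $\rho\in(0,1)$ is attained by a half-space
for a suitable process. On the other hand, $\rho$ does not determine $\beta$. For the
symmetric process on $\RR$ with $\alpha\in(1,2)$, the Mellin transform of the
hitting time of zero in \cite[\S4.2]{KPW} gives
$\beta(\RR\setminus\{0\})=\alpha-1$, although $\rho=1$.
\end{rem}

We now show that, for isotropic processes, half-spaces are the only extremal
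cones. The proof shows that any other cone incurs a defect at every scale.

\begin{thrm}\label{t:rigid}
Let $X$ be isotropic with $\alpha<2$, and let $\Gamma$ be an open cone with
$0<\rho<1$. If $\beta(\Gamma)=\alpha(1-\rho)$, then $\Gamma$ is a half-space, up to
a null set.
\end{thrm}

\begin{proof}
Assume that $\Gamma$ is not a half-space up to a null set. We shall use two
standard facts: $p(x)$ is bounded above and below by positive multiples of
$(1+|x|)^{-d-\alpha}$ (see \cite{BG}), and $\PP(\sup_{u\le1}|X_u|<\eps)>0$ for
every $\eps>0$. The letter $c$ denotes positive constants which do not depend on
$n$ and may change from line to line.

Apply Proposition~\ref{p:defect} to $S_n=X_n$ and $A=\Gamma$, and put
$V_n=\sum_{k<n}u_k=\EE[\tau\wedge n]$. Then \eqref{e:rec} reads
$nu_n=\rho V_n-D_n$. We claim that there is $\eta>0$ such that
\begin{equation}\label{e:claim}
  D_n\ge\eta V_n\qquad\text{for all large }n.
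\end{equation}
Granting this, we have $V_{n+1}=V_n+u_n\le V_n(1+(\rho-\eta)/n)$ for large $n$. So
$V_n=O(n^{\rho-\eta})$, and $u_n\le V_n/n=O(n^{\rho-\eta-1})$. The ratio
$p(y-x)/p(y)$ is bounded in $y$ by some $C_x$, and so conditioning on the first
step gives
\[
  \PP_x(\tau_\Gamma>n)\le\PP_x(X_1,\dotsc,X_n\in\Gamma)\le C_xu_n.
\]
Hence $\beta(\Gamma)\ge\alpha(1-\rho+\eta)$, which proves the theorem.

To prove \eqref{e:claim}, let $n\ge8$, and put
\[
  r=n^{1/\alpha},\qquad h=\lfloor n/4\rfloor,\qquad
  \sigma=\inf\{j\ge0:|S_j|\ge r\},\qquad T=\tau\wedge\sigma\wedge h.
\]
We first compare $\EE[T]$ with $V_n$, by a test function argument as in Pruitt
\cite{Pru}. Fix a smooth function $\varphi\ge0$ with $\varphi(0)=0$ and
$\varphi(y)=1$ for $|y|\ge1$. The generator of $X$ applied to $\varphi$ is
bounded, by $M$ say, and so by scaling
\[
  \EE\,\varphi\bigl((y+X_1)/r\bigr)-\varphi(y/r)\le M/n,\qquad y\in\RR^d.
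\]
Optional stopping gives
$\PP(\sigma<\tau\wedge h)\le\EE\,\varphi(S_T/r)\le M\,\EE[T]/n$. Since $(u_k)$ is
non-increasing and $n\le8h$, it follows that
\begin{equation}\label{e:ET}
  V_n\le 8V_h\le8\bigl(\EE[T]+h\,\PP(\sigma<\tau\wedge h)\bigr)\le8(1+M)\,\EE[T].
\end{equation}

Next, fix a bounded Borel set $K\subset\{|y|\ge1\}$ of positive measure, and
consider the event
\[
  H_K=\{\sigma\le\tau\wedge h,\ S_\sigma\in rK\}.
\]
The lower bound on $p$ gives $\PP(y+X_1\in rK)\ge c/n$ whenever $|y|<r$. The
events $\{\tau\wedge\sigma>j-1,\ S_j\in rK\}$, for $1\le j\le h$, are contained in
$H_K$. They are disjoint, because $\sigma=j$ on the $j$th. Using \eqref{e:ET}, we
obtain
\begin{equation}\label{e:HK}
  \PP(H_K)\ge\frac cn\sum_{j=0}^{h-1}\PP(\tau\wedge\sigma>j)
  =\frac cn\,\EE[T]\ge\frac{c\,V_n}{n}.
\end{equation}

By Lemma~\ref{l:half}, the set $\{\delta_\Gamma=1\}$ has positive measure. It is
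invariant under dilations, and at least one of the following two cases occurs.
For an open ball $B$, we write $B'$ for the concentric ball of twice the radius.

\emph{Case 1: the pairs with $y,z\notin\Gamma$ and $y+z\in\Gamma$ have positive
measure.} The cone $\Gamma$ is a countable union of balls $B$ with
$B'\subset\Gamma$. By Fubini's theorem, we can find such a ball, and a bounded set
$K\subset\Gamma^c\cap\{|y|\ge1\}$ of positive measure, such that
$\Leb\{z\notin\Gamma:y+z\in B\}\ge c$ for all $y\in K$. Hence
\[
  \PP(X_v\notin\Gamma,\ y+X_v\in B)\ge c,\qquad y\in K,\ v\in[1/4,1].
\]
Fix an integer $m\in[n/2,n]$. On $H_K$ we have $(m-\sigma)/n\in[1/4,1]$. By the
strong Markov property and scaling, there is conditional probability at least
$c$, given $H_K$, that
\[
  S_m-S_\sigma\notin\Gamma,\qquad S_m\in rB,\qquad S_{m+1},\dotsc,S_n\in rB'.
\]
When this happens, the event in \eqref{e:Dn} occurs with $k=\sigma$. Summing over
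$m$ gives $D_n\ge cn\,\PP(H_K)$.

\emph{Case 2: the pairs with $y,z\in\Gamma$ and $y+z\notin\Gamma$ have positive
measure.} For some $R$, the continuous function
$y\mapsto\Leb\{z\in\Gamma:|z|<R,\ y+z\notin\Gamma\}$ is positive at a point of
$\Gamma\cap\{|y|>1\}$. So there is a ball $K$, with
$K'\subset\Gamma\cap\{|y|>1\}$, such that
\[
  \PP(X_v\in\Gamma,\ y+X_v\notin\Gamma)\ge c,\qquad y\in K',\ v\in[1/4,1].
\]
Fix an integer $k\in[n/2,3n/4]$. There is conditional probability at least $c$,
given $H_K$, that
\[
  S_\sigma,\dotsc,S_k\in rK',\qquad S_n-S_k\in\Gamma,\qquad S_n\notin\Gamma.
\]
When this happens, the event in \eqref{e:Dn} occurs with $m=n$. Summing over $k$
gives $D_n\ge cn\,\PP(H_K)$ again.

In both cases, \eqref{e:claim} follows from \eqref{e:HK}.
\end{proof}

\subsection{The Friedland--Hayman inequality}

The bound \eqref{e:beta} is linear in $\rho$, so it may be summed over disjoint
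cones.

\begin{cor}\label{c:FH}
If $\Gamma_1,\dotsc,\Gamma_k$ are disjoint non-empty open cones, then
\[
  \beta(\Gamma_1)+\dotsb+\beta(\Gamma_k)\ge\alpha(k-1).
\]
In particular, $\beta(\Gamma_1)+\beta(\Gamma_2)\ge\alpha$. If $X$ is isotropic and
$\alpha<2$, equality in the latter requires $\Gamma_1$ and $\Gamma_2$ to be
complementary half-spaces, up to null sets.
\end{cor}

\begin{proof}
Add the inequalities \eqref{e:beta}, using $\sum_i\rho(\Gamma_i)\le1$. For the last
claim, note that $0<\rho(\Gamma_i)<1$, and apply Theorem~\ref{t:rigid}.
\end{proof}

Let $X$ be isotropic with $\alpha<2$. Terracini, Verzini and Zilio
\cite{TVZ14,TVZ16} prove a monotonicity formula of Alt--Caffarelli--Friedman type
for the extension problem of $(-\Delta)^{\alpha/2}$. In it, each of two Dirichlet
integrals over a half-ball of radius $r$ is normalised by $r^{-2\nu}$, where
$\nu=\nu^{\mathrm{ACF}}$ is defined by a partition problem on the sphere. As is
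recalled in \cite{TTV}, symmetrisation reduces this problem to
\[
  \nu^{\mathrm{ACF}}=\frac12\inf_{0\le\theta\le\pi}
  \bigl(\beta(\Gamma_\theta)+\beta(\Gamma_{\pi-\theta})\bigr).
\]
Here $\Gamma_\theta$ is the circular cone of half-angle $\theta$, and the
degenerate values $\theta=0$ and $\theta=\pi$ are assigned the exponents $\alpha$
and $0$. It was known that $0<\nu^{\mathrm{ACF}}\le\alpha/2$, the upper bound
coming from $\theta=\pi/2$. Corollary~\ref{c:FH} supplies the matching lower
bound.

\begin{cor}
For every $\alpha\in(0,2)$ and every dimension, $\nu^{\mathrm{ACF}}=\alpha/2$.
\end{cor}

A principal use of that monotonicity formula is to prove Liouville theorems for
functions with disjoint supports. We finish by deriving such a theorem directly
from \eqref{e:WHineq}. This needs no extension problem, and so it applies to every
strictly stable process. Call a continuous function $g\ge0$ \emph{subharmonic} if
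$g(x)\le\EE_x[g(X_t)]$ for all $x$ and $t$.

\begin{thrm}\label{t:liouville}
Let $g_1,\dotsc,g_k$ be non-negative, continuous, subharmonic functions, none
identically zero, such that $g_ig_j=0$ for $i\ne j$. Suppose that
$g_i(x)=O(|x|^{\gamma_i})$ as $|x|\to\infty$, where $0<\gamma_i<\alpha$. Then
\[
  \gamma_1+\dotsb+\gamma_k\ge\alpha(k-1).
\]
\end{thrm}

\begin{proof}
Let $g$ be one of the functions and $\gamma$ its exponent. Choose $x$ with
$g(x)>0$, and let $A=\{y:g(x+y)>0\}$, which is open. The process $g(x+X_t)$ is a
right-continuous submartingale, and it vanishes at time $\tau_A$ if that time is
finite. Optional stopping gives $g(x)\le\EE[g(x+X_t);\ \tau_A>t]$ for each $t$.
Integrating against $qe^{-qt}\dd t$ and using \eqref{e:WHineq}, we obtain
\[
  g(x)\le e^{-\nu_q(A^c)}\,\EE[g(x+Y_A)].
\]

Now $|Y_A|\le Z_q$, where $Z_q=\sum_i|\xi_i|$ is the sum over the Poisson process
of intensity $\nu_q$. By scaling, $Z_q$ has the law of $q^{-1/\alpha}Z_1$. The
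variable $Z_1$ is infinitely divisible, and
\[
  \int|y|^\gamma\,\nu_1(\dd y)
  =\EE[|X_1|^\gamma]\int_0^\infty e^{-u}u^{\gamma/\alpha-1}\,\dd u<\infty,
\]
so $\EE[Z_1^\gamma]<\infty$ by \cite[Theorem 25.3]{Sato}. It follows that
$\EE[g(x+Y_A)]=O(q^{-\gamma/\alpha})$ as $q\downarrow0$, and hence that
$\nu_{1/t}(A^c)\le(\gamma/\alpha)\log t+O(1)$ as $t\to\infty$. We use \eqref{e:cut},
and then \eqref{e:TV} to move the starting point from $x$ to $0$, and find
\[
  \int_1^t\PP\bigl(g(X_u)=0\bigr)\,\frac{\dd u}{u}\le\frac\gamma\alpha\log t+O(1).
\]
At every point, at least $k-1$ of the functions vanish. Summing over the functions
gives $(k-1)\log t\le\alpha^{-1}(\gamma_1+\dotsb+\gamma_k)\log t+O(1)$, and we let
$t\to\infty$.
\end{proof}

For the isotropic process, the functions $(x_1^+)^{\alpha/2}$ and
$(x_1^-)^{\alpha/2}$ show that the bound is attained when $k=2$.

\section{Concluding remarks}

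Lemma~\ref{l:key} makes no reference to addition, and its consequences are not
restricted to random walks. Suppose that, for each $n$, the event $F_n$ is a
symmetric function of the first $n$ terms of an independent, identically
distributed sequence, and that $\PP(F_n)\le\rho$. The proof of
Proposition~\ref{p:defect} shows that
\[
  \PP(F_1\cap\dotsb\cap F_n)\le\frac{\rho(\rho+1)\dotsm(\rho+n-1)}{n!}.
\]
Equality holds for the event that a stable random walk with positivity parameter
$\rho$ is positive at time $n$.

It is essential, however, that $f$ takes only two values. If $E=\{1,2\}$, with
$f(\{1\})=1$, $f(\{2\})=-1$ and $f(E)=0$, then $N_2=\pm1$, whereas the sum on the
right of \eqref{e:comb} is always zero.

Finally, our results bound the exit exponent of a cone but do not compute it. By
\eqref{e:rec}, the difference $\beta(\Gamma)/\alpha-(1-\rho)$ is governed by the
ratio $D_n/V_n$ from the proof of Theorem~\ref{t:rigid}. It would be interesting to
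bound this ratio below in terms of the distance from $\Gamma$ to the nearest
half-space.

\end{document}
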